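\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title[The birational rigidity problem]{The birational rigidity problem for three-dimensional Mori fibre spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that birational rigidity of three-dimensional Mori fibre spaces over $\overline\QQ$ is decidable. More generally, for any $m$ one can decide whether such a threefold has at most $m$ Mori structures, and list them if it does. We also prove that this condition is constructible in families. No assumption is made on the base, and arbitrary $\QQ$-factorial terminal singularities are allowed.
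\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A uniruled threefold is birational to a Mori fibre space, and usually to many. Two Mori fibre spaces $X\to S$ and $X'\to S'$ are \emph{square equivalent} if some birational map $S\dashrightarrow S'$ lifts to an isomorphism of the generic fibres. We call an equivalence class a \emph{Mori structure}. Let $\cP(X)$ be the set of Mori structures whose total space is birational to $X$. Its cardinality is the \emph{pliability} of $X$ \cite{CM}, and $X\to S$ is \emph{birationally rigid} if the pliability is one \cite{Co00}. Can one decide, from the equations of $X\to S$, whether it is birationally rigid? What kind of subset do the rigid members of a family form?

Since the work of Iskovskikh and Manin on quartics \cite{IM}, rigidity has been proved for many particular families. The general results closest to these questions are the following.
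\begin{enumerate}
\item There are sufficient conditions for rigidity of conic bundles \cite{Sa} and of del Pezzo fibrations \cite{Pu}. Necessary and sufficient conditions were conjectured for suitable models in \cite{Gr,BCZ}. The criterion of \cite{Gr} fails for singular del Pezzo fibrations \cite{Ab}.
\item Corti conjectured that rigidity is open in families \cite[Conj.~1.4]{Co00}. Cheltsov and Grinenko \cite{CG} disproved this for Fano threefolds and for del Pezzo fibrations. For Fano varieties there is a constructibility theorem of Shokurov and Choi \cite[Cor.~7.8]{SC}; see also the introduction of \cite{Zhu}.
\item Prokhorov and Shokurov \cite{PS} study the Sarkisov links of conic bundles and obtain birational boundedness results for non-rigid ones.
\end{enumerate}
We answer both questions for all three-dimensional Mori fibre spaces, and for every finite value of the pliability.

\begin{thm}\label{thm:main}
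There is an algorithm which, given a three-dimensional Mori fibre space $X\to S$ over $\overline\QQ$ and an integer $m\ge1$, decides whether $\#\cP(X)\le m$, and if so lists $\cP(X)$. In particular, birational rigidity is decidable in dimension three.
\end{thm}

\begin{thm}\label{thm:family}
In a family of three-dimensional Mori fibre spaces over a variety in characteristic zero, the members of pliability at most $m$ form a constructible set. In particular, so do the birationally rigid members.
\end{thm}

It follows that birational equivalence of two such Mori fibre spaces is decidable when one of them is rationally connected and has finite pliability (Corollary \ref{cor:bir}).

\begin{rem}
The algorithm contains one finite piece of data, independent of the input: a family containing all Sarkisov links over a point. We prove that this family exists, but do not write it down. We do not decide whether the pliability is finite, nor whether a threefold is rational.
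\end{rem}

The proof uses the Sarkisov program. If the base has positive dimension, a Mori structure has an unbounded collection of models, and a link to another structure may start from any of them. We therefore work with generic fibres throughout. Links over a curve are reduced to a finite list by the geometry of surfaces over a function field. Links over a point form a bounded family, and it remains to find which members of a bounded family carry a given structure. For this we bound the degree of a square equivalence. In one case, conic bundles over Halphen surfaces, the bound holds only after composing with an automorphism.

Several ingredients come from earlier work. The minimal models of Section \ref{sec:conic} are the order two case of the theory of Chan and Ingalls \cite{CI}. Lemma \ref{lem:five} rests on Skorobogatov's description of quartic del Pezzo surfaces \cite{Sk}, whose birational consequences are developed by Shramov and Trepalin \cite{ST}. The two covers in Lemma \ref{lem:four} are those of Donagi's tetragonal construction \cite{Do}; for tetragonal conic bundles see also \cite{PS}. We include proofs of the forms that we need.

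Section \ref{sec:prelim} fixes conventions. Sections \ref{sec:links} and \ref{sec:curve} treat links over a point and over a curve. Sections \ref{sec:dp} and \ref{sec:conic} show how to recognize a structure in a family. The two theorems are proved in Sections \ref{sec:alg} and \ref{sec:family}.

\section{Preliminaries}\label{sec:prelim}

The ground field $k$ is algebraically closed of characteristic zero. In statements about algorithms, $k=\overline\QQ$, varieties are given by equations, and morphisms by their graphs. Results quoted over $\mathbb C$ hold over $k$ by the Lefschetz principle.

A \emph{Mori fibre space} is a morphism $X\to S$ with connected fibres from a $\QQ$-factorial terminal projective variety onto a normal projective variety of smaller dimension, such that $\rho(X/S)=1$ and $-K_X$ is relatively ample. From now on $\dim X=3$. The generic fibre is a Fano threefold, a smooth del Pezzo surface of Picard number one, or a smooth conic.

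Conversely, a smooth del Pezzo surface of Picard number one over the function field of a curve defines a Mori structure, and so does a smooth conic over the function field of a surface. Indeed, take a smooth projective model over a smooth projective base and run the relative minimal model program. The generic fibre has no birational contraction and no nontrivial fibration, so it is also the generic fibre of the output.

We may therefore represent a structure by any morphism of projective varieties with the right generic fibre. A \emph{family of structures} $(M_t)_{t\in T}$ consists of projective morphisms $\mathcal X\to\mathcal S\to T$ whose fibre over each closed point $t$ represents a structure $M_t$. Here $T$ is a finite disjoint union of varieties.

We use standard algorithms for normalization, resolution, factorization and coherent cohomology. Hilbert schemes with a given Hilbert polynomial, their universal families, and intersection numbers are computable \cite{PTL,Ya}. Global generation and very ampleness are decidable \cite{Ya}. An object over $\overline\QQ$ that is known to exist, and whose required properties can be verified by a finite computation, can be found by enumeration. We then say that it is found \emph{by search}.

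\begin{lem}\label{lem:qe}
Suppose that we are given finitely many families, over $T$, of constructible subsets of projective spaces, and an integer $N$. Consider a first-order assertion about the fibres at $t$ in which one may also quantify over closed subvarieties of degree at most $N$, and prescribe the number of irreducible components of a given dimension in the closure of a definable set. The set of $t$ satisfying the assertion is constructible and computable.
\end{lem}

\begin{proof}
A subvariety of degree at most $N$ is the zero set of forms of degree $N$, so it is described by a tuple of bounded length. By B\'ezout's inequality, the number and degrees of the components of the closure of a set defined by a given formula have computable bounds, independent of the parameters; see \cite{He}. Thus irreducibility and decomposition into components are first-order conditions. Dimension and degree are expressed by linear sections. Now apply effective quantifier elimination.
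\end{proof}

\section{Sarkisov links}\label{sec:links}

We use the Sarkisov program \cite{Co95,HM} in the form given in \cite[Def.~3.1, Lem.~3.7, Thm.~4.28]{BLZ}.

\begin{thm}\label{thm:sarkisov}
Every birational map between Mori fibre spaces is a composition of isomorphisms of Mori fibre spaces and links. The ends $X_1\to S_1$ and $X_2\to S_2$ of a link are the two outputs of the two-ray game on a fibration $Z\to B$ with $\dim B<3$ and $\rho(Z/B)=2$. Here $Z$ is a Mori dream space over $B$, the divisor $-K_Z$ is big over $B$, and $Z$ and the outputs of all its $D$-minimal model programs over $B$ are $\QQ$-factorial and terminal.
\end{thm}

In particular there are birational contractions $Z\dashrightarrow X_i$ and morphisms $S_i\to B$ with connected fibres. We speak of a link \emph{over $B$}.

If $\dim B=2$, the maps $S_i\to B$ are birational and the generic fibres are birational smooth curves. The ends have the same structure.

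Let $\dim B=1$ and $L=k(B)$. Contracting a negative curve of nonnegative canonical degree on $Z_L$ would produce a non-terminal output. Hence $Z_L$ is a del Pezzo surface; cf.\ \cite[Cor.~3.6]{BLZ}. If $\rho(Z_L)=1$, it is the generic fibre of both ends. If $\rho(Z_L)=2$, the two-ray game restricts to the two extremal contractions of $Z_L$.

If $B$ is a point, the $(-K_Z)$-minimal model program contracts no divisor, since such a divisor would have negative discrepancy over the output. We may thus take $Z$ in the class $\mathcal W$ of $\QQ$-factorial terminal threefolds of Picard number two with $-K$ nef and big. These are rationally connected \cite{Zh}, and they form a bounded family \cite[Thm.~1.1]{Bi}.

\begin{prop}\label{prop:links}
There are two families of structures $(M_{1,t})$ and $(M_{2,t})$ over the same $T$ with the following properties.
\begin{enumerate}
\item For every $t$, the two total spaces are rationally connected and birational to each other.
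\item The ends of every link over a point, in either order, have structures $(M_{1,t},M_{2,t})$ for some $t$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a projective family $\mathcal Z\to T$ containing all members of $\mathcal W$. By Noetherian induction we may assume that $T$ is integral and that the fibres in $\mathcal W$ are dense. We may also shrink $T$ and pass to finite covers. Let $\eta$ be the geometric generic point and $\mathcal Y\to\mathcal Z$ a simultaneous resolution. We may assume that $Z_\eta$ has rational singularities.

The groups $H^1(\mathcal O_{Y_t})$ and $H^2(\mathcal O_{Y_t})$ vanish when $Z_t\in\mathcal W$, hence for all $t$. So $\rho(Y_t)=b_2(Y_t)$, and specialization is an isomorphism
\begin{equation}\label{eq:sp}
\Pic(Y_\eta)_\QQ\longrightarrow\Pic(Y_t)_\QQ .
\end{equation}
Choose $t$ with $Z_t\in\mathcal W$. A class pulled back from $Z_t$ corresponds to a class that is numerically trivial over $Z_\eta$, because contracted curves specialize to contracted curves. It descends to a $\QQ$-Cartier class on $Z_\eta$ by \cite[12.1.4]{KM}. Thus $Z_\eta$ is $\QQ$-factorial of Picard number two, with the same discrepancies as $Z_t$. Its anticanonical class is nef and big, again by specialization. It is therefore a Mori dream space \cite[Cor.~1.3.2]{BCHM}.

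Spread out its finitely many $\QQ$-factorial birational contractions, together with their extremal contractions, and choose $\mathcal Y$ to dominate all of them. By \eqref{eq:sp}, after shrinking $T$, the fibres of each model are $\QQ$-factorial and have constant Picard number, one or two. Discrepancies and the types of the contractions are also constant. For a model of Picard number two, the two contractions still give the two boundary rays of the nef cone. So the entire two-ray game of $Z_t$ is the specialization of that of $Z_\eta$. Take all ordered pairs of Mori fibre spaces occurring in it.
\end{proof}

\section{Links over a curve}\label{sec:curve}

Let $L$ be the function field of a curve $B$. By Tsen's theorem $\Br(L)=0$, and every smooth conic over $L$ is $\PP^1_L$.

Consider a conic over $L(x)$. The nonzero residues of its Brauer class define a finite subscheme $\delta\subset\PP^1_L$ and an \'etale double cover $\tilde\delta\to\delta$. We call $(\PP^1_L,\delta,\tilde\delta)$ its \emph{ramification datum} and put $r=\deg\delta$. Since $\Br(\PP^1_L)=0$, the datum determines the conic. The conic has a \emph{relatively minimal model}: a smooth conic bundle $V\to\PP^1_L$ with $\rho(V)=2$. Its singular fibres lie over $\delta$, their components are parametrized by $\tilde\delta$, and $K_V^2=8-r$.

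\begin{lem}\label{lem:curve}
Suppose that the ends of a link over $B$ have different structures. Then $Z_L$ has Picard number two and degree at least three. Each end is either a del Pezzo fibration of degree at least four, or a conic bundle with $r\le5$ having $Z_L$ as a relatively minimal model.
\end{lem}

\begin{proof}
We saw that $\rho(Z_L)=2$. In degree one or two, the Bertini or Geiser involution acts as $-1$ on $K_{Z_L}^\perp$. It exchanges the two extremal rays, so the ends would have the same structure. The last assertion follows.
\end{proof}

\begin{lem}\label{lem:rational}
A del Pezzo fibration of degree at least five has infinite pliability. So does a conic bundle given by a conic over $L(x)$ with $r\le3$.
\end{lem}

\begin{proof}
A smooth geometrically rational projective surface over $L$ has an $L$-point \cite{GHS}, and is $L$-rational if $K^2\ge5$ \cite{Is96}. So the threefold is birational to $\PP^2\times B$. For each quadratic extension $L'/L$, the Weil restriction of $\PP^1_{L'}$ is an $L$-rational del Pezzo surface of Picard number one. The genus of $L'$ is an invariant of its structure, and is unbounded.
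\end{proof}

\begin{lem}\label{lem:five}
Blowing up an $L$-point gives a canonical bijection between isomorphism classes of quartic del Pezzo surfaces over $L$ of Picard number one and isomorphism classes of ramification data of conics with $r=5$. If a link as in Lemma \ref{lem:curve} has an end of either kind, its other end is the corresponding structure.
\end{lem}

\begin{proof}
Let $W\subset\PP^4_L$ be such a surface. The pencil $\Lambda$ of quadrics containing $W$ has five singular members. Each is a cone of rank four with two families of planes. This defines a datum on $\Lambda$.

Take $p\in W(L)$. At most two lines pass through $p$, and their sum is defined over $L$. As $\Pic W=\ZZ K_W$, there are none. The blow-up of $p$ is thus a cubic surface, with the conic bundle given by the hyperplanes containing $T_pW$. The map $Q\mapsto T_pQ$ identifies $\Lambda$ with its base. For singular $Q$, the section $Q\cap T_pQ$ consists of one plane from each family, and these cut out the components of a singular fibre. So the ramification datum is the one just defined, independently of $p$.

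The datum determines $W$. Indeed, over $\bar L$ write $W$ as
$\sum x_i^2=\sum\lambda_ix_i^2=0$.
For a second surface $W'$, the geometric isomorphisms $W\to W'$ inducing a given isomorphism of the five-pointed pencils form a torsor under the group $(\ZZ/2)^4$ of sign changes. Changing the sign of $x_i$ exchanges the two families of planes on exactly four cones. So this group acts faithfully, by all even numbers of exchanges. Let $\varphi$ be an $L$-isomorphism of the data. Either $\varphi$ or its composite with all five exchanges is induced by a unique geometric isomorphism. By uniqueness, that isomorphism is defined over $L$.

Finally, every relatively minimal model with $r=5$ is a smooth cubic surface \cite{Is80}; see also \cite[Prop.~4.25]{BFSZ}. If $F$ is its fibre class, its other extremal contraction blows down the line of class $-K-F$ to an $L$-point on a quartic del Pezzo surface of Picard number one. This proves surjectivity and the assertion about links, since $Z_L$ has degree three in both cases.
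\end{proof}

If $r=4$ and a relatively minimal model is a del Pezzo surface, its other extremal contraction is the conic bundle $|-K-F|$, again with four singular fibres. We call the resulting structure a \emph{partner} of the given conic over $L(x)$.

\begin{lem}\label{lem:four}
A conic over $L(x)$ with $r=4$ has at most two partners, and we can compute a list containing exactly these, possibly with a repetition.
\end{lem}

\begin{proof}
Over $\bar L$, the cover $\tilde\delta\to\delta=\{x_1,\dots,x_4\}$ has sixteen sections. Divide them into two classes $\Sigma_+$ and $\Sigma_-$, two sections being in the same class when they differ at an even number of points. Let $\iota$ change a section at all four points, and let $s_{ij}$ be the section obtained by changing $s$ at $x_i$ and $x_j$.

Let $V$ be a del Pezzo model, and identify the components of its singular fibres with $\tilde\delta$. Over $\bar L$ it is the blow-up of $\PP^1\times\PP^1$ at points $(x_i,y_i)$ with distinct $y_i$; we take all coordinates finite. The singular fibres of $|-K-F|$ are $H_i+H_i'$, where $H_i$ is the transform of $y=y_i$ and $H_i'$ is that of the $(1,1)$-curve through the other three points. These eight curves are sections of the first bundle. Recording the components that they meet identifies them, Galois equivariantly, with one class $\Sigma_\epsilon$. If $H_1$ corresponds to $s$, then $H_j$ corresponds to $s_{1j}$, and $H_i'$ is obtained from $H_i$ by $\iota$.

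The second pencil consists of the curves $xq_2(y)=q_1(y)$ with $\deg q_1,\deg q_2\le2$ and $q_1(y_i)=x_iq_2(y_i)$. Put
$u_i=q_2(y_i)/\prod_{j\ne i}(y_i-y_j)$.
By Lagrange interpolation, the possible vectors $u$ are those with $\sum u_i=\sum x_iu_i=0$. Equivalently,
\[
u_i=\frac{l(x_i)}{\prod_{j\ne i}(x_i-x_j)},\qquad \deg l\le1 .
\]
The member contains $H_i$ exactly when $l(x_i)=0$. Hence the points of the second base corresponding to $s,s_{12},s_{13},s_{14}$ have the same cross-ratio as $x_1,x_2,x_3,x_4$.

Now let two del Pezzo models have the same $\epsilon$. The identity of $\Sigma_\epsilon/\iota$ extends to an isomorphism of their second bases. It is unique, hence defined over $L$, and it identifies the ramification data. So the partner depends only on $\epsilon$.

We show that both values occur. Fix a relatively minimal model $V_0$ over $L$. Over $\bar L$, take a del Pezzo surface $V$ as above, and label the components of its singular fibres so as to obtain a prescribed $\epsilon$. Over the completed local ring at each $x_i$, the two labelled surfaces are isomorphic. These local isomorphisms form an open subset of the set of isomorphisms of generic fibres. Weak approximation for $\PGL_2$ gives a birational map $(V_0)_{\bar L}\dashrightarrow V$ over $\PP^1$ which is an isomorphism near the singular fibres and respects the labels. It is a composition of elementary transformations in smooth fibres, say $n$ of them.

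Sequences of $n$ such transformations of $V_0$ are parametrized by a tower of smooth $L$-varieties, each stage being the union of the smooth fibres of the surface obtained so far. This variety is geometrically irreducible, and its $L$-points are dense. The sequences ending in a del Pezzo surface form a nonempty open subset. On it $\epsilon$ is constant, since lines deform and keep their intersection numbers. Thus the prescribed $\epsilon$ occurs over $L$. We find one model for each $\epsilon$ by search.
\end{proof}

\section{Fano threefolds and del Pezzo fibrations}\label{sec:dp}

A family of Fano threefolds is \emph{prepared} if it is given in $\PP^N\times T$, with each fibre embedded by $|-nK|$ for a fixed $n$. A family of del Pezzo fibrations is \emph{prepared} if its base is $\PP^1\times T$ and, over an open subset surjecting onto $T$, its fibres are smooth del Pezzo surfaces of constant degree, embedded in a fixed $\PP^N$ by $|-3K|$.

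\begin{prop}\label{prop:dp}
Let $M$ be the structure of a Fano threefold, or of a del Pezzo fibration of degree at most four over $\PP^1$. For a prepared family $(M_t)$ of the same kind, the set $\{t: M_t=M\}$ is constructible and computable.
\end{prop}

\begin{proof}
For a Fano threefold $X$, the set is empty unless $-nK_X$ is Cartier and very ample with $N+1$ sections. In that case we embed $X$ in $\PP^N$, and the condition is projective equivalence. This is first-order.

For a del Pezzo fibration $X\to\PP^1$ we may assume that the degrees agree. Embed the fibres $X_x$ in $\PP^N$ over an open subset of $\PP^1$. For $\sigma\in\PGL_2$ let
\[
I_{t,\sigma}=\{(x,\gamma)\in\PP^1\times\PGL_{N+1}:\ \gamma(X_{t,x})=X_{\sigma(x)}\},
\]
where $x$ is restricted to the open set on which both embeddings are defined. A del Pezzo surface of degree at most four has finitely many automorphisms, so $I_{t,\sigma}\to\PP^1$ has finite fibres. We have $M_t=M$ if and only if this map has a rational section for some $\sigma$. The closure of such a section is a component of $\overline{I_{t,\sigma}}$. Its degree therefore has a computable bound independent of $(t,\sigma)$, and Lemma \ref{lem:qe} applies.
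\end{proof}

\section{Conic bundles}\label{sec:conic}

\subsection{Minimal pairs}

A \emph{pair} $(S,\alpha)$ consists of a smooth projective birationally ruled surface and the class $\alpha\in\Br(k(S))$ of a conic. Two pairs define the same structure exactly when a birational map identifies their classes. Let $\Delta$ be the ramification curve of $\alpha$. Its residues are nontrivial double covers of the normalized components of $\Delta$. They determine $\alpha$, since $\Br(S)=0$. By the reciprocity law of Artin and Mumford \cite{AM}, at each point an even number of branches of $\Delta$ carry a branch point of their cover.

The pair is \emph{standard} if $\Delta$ has only nodes and the covers are branched on both branches at each node. Put
\[
D=2K_S+\Delta .
\]
Since $\PP^1$ is simply connected, reciprocity shows that, when $\Delta$ is nodal, the exceptional curve of a point blow-up is ramified exactly when the point is a node at which the covers are branched. Thus every pair has a standard model. Moreover, the blow-up $p\colon S'\to S$ of a standard pair is standard, and
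\begin{equation}\label{eq:disc}
D'=p^*D+aE,\qquad
a=\begin{cases}1&\text{if the centre lies on }\Delta,\\2&\text{otherwise.}\end{cases}
\end{equation}
A standard pair is \emph{minimal} if $D$ is nef. Then $D$ is semiample, by abundance for the klt surface pair $(S,\frac12\Delta)$ \cite{Fu}.

\begin{lem}\label{lem:morphism}
Let $(S,\alpha)$ be minimal and $(S',\alpha')$ standard. A birational map $g\colon S'\dashrightarrow S$ with $g^*\alpha=\alpha'$ is a morphism.
\end{lem}

\begin{proof}
Otherwise resolve $g$ by a shortest sequence of blow-ups $Y\to S'$. The last exceptional curve $E$ is not contracted by $q\colon Y\to S$, and $D_Y\cdot E<0$ by \eqref{eq:disc}. But $D_Y$ is the sum of $q^*D$ and an effective $q$-exceptional divisor, so $D_Y\cdot E\ge0$.
\end{proof}

Put $P=D$ if $S$ is rational. Otherwise put $P=D+F$, where $F$ is the fibre class of the Albanese ruling.

\begin{prop}\label{prop:types}
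Every pair has a standard model of one of the following types, and we can find one.
\begin{enumerate}
\item[(A)] It is minimal, and $NP-K_S$ is big for some integer $N\ge1$. If $S$ is rational and $D\equiv0$, then $S$ is $\FF_0$ or $\FF_2$.
\item[(B)] It is minimal, $S$ is rational with a relatively minimal genus one fibration, and $D\equiv-cK_S$ for an integer $c\ge1$.
\item[(C)] Either $S$ is a $\PP^1$-bundle and $\Delta$ has degree at most three on the fibres; or $S=\PP^2$ and $\deg\Delta\le5$; or $D\equiv0$ and $S$ has a birational morphism to $\PP^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with a standard pair. A smooth rational component of $\Delta$ carries at least two branch points. Hence
\begin{equation}\label{eq:adj}
(K_S+\Delta)\cdot C=2p_a(C)-2+(\Delta-C)\cdot C\ge0
\end{equation}
for every component $C$ of $\Delta$. It follows that every $D$-negative curve is $K_S$-negative.

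If $D$ is not nef, take a $D$-negative extremal ray. If its contraction is not birational, we are in case (C). Otherwise it contracts a $(-1)$-curve $E$ with $\Delta\cdot E\le1$. If $E\not\subset\Delta$, it meets $\Delta$ in at most one point, transversally. If $E\subset\Delta$, it meets the rest of $\Delta$ in exactly two nodes. In both cases the contracted pair is standard. So we may assume that the pair is minimal.

If $S$ is irrational, then either $P^2>0$, or $P$ is numerically a positive multiple of $F$. In both cases $NP-K_S$ is big for large $N$. Now let $S$ be rational. If $D$ is big, or defines a fibration in rational curves, we again obtain (A).

Suppose that $D$ defines a fibration with general fibre $F$ of positive genus. From $2K_S\cdot F=-\Delta\cdot F\le0$ we see that $F$ has genus one and $\Delta$ is vertical. For a component $C$ of $\Delta$ we have $D\cdot C=0$, so $K_S\cdot C\le0$ by \eqref{eq:adj}. Since $D\cdot K_S=0$, we get $2K_S^2=-K_S\cdot\Delta\ge0$. The fibration is therefore relatively minimal, and $F$ is a positive multiple of $-K_S$. Thus $D\equiv-cK_S$ with $c>0$. Intersecting with a $(-1)$-curve shows that $c\in\ZZ$. This is (B).

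If $D\equiv0$, then $\Delta\equiv-2K_S$ is nef by \eqref{eq:adj}. A rational surface with $-K_S$ nef is $\FF_0$ or $\FF_2$, or has a birational morphism to $\PP^2$. This gives (A) or (C).

A model is found by search. Nefness is certified by a globally generated multiple of $D$. Bigness is certified by an effective divisor in $|a(NP-K_S)-H|$ for some $a\ge1$, with $H$ very ample.
\end{proof}

\subsection{Pencils of rational curves}

By a \emph{pencil} we mean a subfield $L\subset k(S)$ containing $k$ with $k(S)=L(x)$. It has the invariant $r$ of Section \ref{sec:curve}. On a standard pair, let $\ell$ be its general member and let $m_i$ be the multiplicities of its base points, including infinitely near ones. By \eqref{eq:disc},
\begin{equation}\label{eq:r}
r-4=D\cdot\ell+\sum a_im_i,\qquad a_i\in\{1,2\}.
\end{equation}
In particular $r\ge4$ on a minimal pair.

\begin{prop}\label{prop:C}
In case (C) the pliability is infinite.
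\end{prop}

\begin{proof}
For a $\PP^1$-bundle, use Lemma \ref{lem:rational}. The same lemma applies to $\PP^2$ when $\deg\Delta\le4$: take the lines through a smooth point of $\Delta$, or through any point if $\Delta=\emptyset$.

In the remaining cases we construct infinitely many pencils $L_p$ with $r=5$. By Lemma \ref{lem:five}, each gives a quartic del Pezzo fibration. If $L_p$ and $L_{p'}$ give the same structure, then a birational automorphism of $(S,\alpha)$ carries one pencil to the other. It suffices to show that, for fixed $p$, this happens for only finitely many $p'$.

Let $\Delta\subset\PP^2$ be a quintic, and take the lines through $p\notin\Delta$. The ramified points of the generic member are the generic points of $\Delta$. So an equivalence induces an automorphism $\theta$ of the normalization of $\Delta$, preserving the preimages of the nodes and carrying the fibres of one projection to those of the other. There are finitely many such $\theta$, because $K_{\PP^2}+\Delta$ is ample. Moreover $p$ and $\theta$ determine $p'$, as the intersection of the lines spanned by two general fibres.

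Let $D\equiv0$ and let $S\to\PP^2$ be birational. The image of $\Delta$ is a sextic. Take the lines through a general point $p$ of one of its components; then $r=5$ by \eqref{eq:r}. By Lemma \ref{lem:morphism}, an equivalence is an automorphism of $S$. It preserves $\Delta$ and the pullback of the class of a line, and takes $p$ to $p'$. The automorphisms preserving $\Delta$ and this class form a linear algebraic group. If that group were infinite, it would contain $\mathbb G_a$ or $\mathbb G_m$. The general orbit of this subgroup misses $\Delta$, so the orbits would form a pencil with $r\le2$. This contradicts \eqref{eq:r}.
\end{proof}

\begin{prop}\label{prop:pencils}
In cases (A) and (B) there are finitely many pencils with $r\le5$, and we can list them.
\end{prop}

\begin{proof}
An irrational $S$ has only the Albanese pencil, so let $S$ be rational. If a pencil with $r\le5$ has a base point, then \eqref{eq:r} gives $D\cdot\ell=0$ and $\ell^2=1$. The Hodge index theorem gives $D\equiv0$. This is impossible, since $\FF_0$ and $\FF_2$ have even intersection forms. Thus $\ell$ is a smooth rational curve with
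\[
\ell^2=0,\qquad K_S\cdot\ell=-2,\qquad D\cdot\ell\le1 .
\]
In case (B), $D\cdot\ell=2c\ge2$, so there is no such pencil. In case (A), with $a(NP-K_S)-H$ effective, we have $H\cdot\ell\le a(N+2)$. Compute the Hilbert scheme of smooth rational curves of at most this degree, and test the displayed conditions on one curve from each component. A curve satisfying them moves in a base point free pencil, determined by its class.
\end{proof}

\subsection{Recognition in a family}

The following reduction uses the translations of a Halphen surface; for these see \cite[\S2]{CD}.

\begin{lem}\label{lem:halphen}
Let $(S,\alpha)$ be of type (B), let $H$ be very ample, and put $f=-K_S$. Given $b$, we can compute $b'$ with the following property. For every nef class $h\in\Pic S$ with $0<h^2\le b$ and $h\cdot f\le b$, there is an automorphism $\tau$ of $(S,\alpha)$ with $H\cdot\tau_*h\le b'$.
\end{lem}

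\begin{proof}
The space $\Lambda=f^\perp/\QQ f$, formed in $\Pic(S)_\QQ$, is negative definite. Let $R\subset\Lambda$ be spanned by the components of the fibres. Let $G$ be the group of automorphisms of $(S,\alpha)$ which fix the classes of these components and act trivially on $\Lambda$. There is a homomorphism $\mu\colon G\to R^\perp$ defined by
\[
\tau_*x-x\equiv(x\cdot f)\,\mu(\tau)\pmod{\QQ f}.
\]

We claim that its image spans $R^\perp$. The Mordell--Weil group $J$ of the Jacobian of the generic fibre acts on $S$ by translations. Restriction to the generic fibre identifies $\Lambda/R$ with $J\otimes\QQ$. Translation by $j$ changes a divisor class of degree $d$ on the generic fibre by $dj$. In particular it acts trivially on $\Lambda/R$.

A subgroup of finite index in $J$ preserves every component of every fibre. Each component of $\Delta$ has finitely many double covers branched only at the nodes, so a further subgroup of finite index preserves $\alpha$. Its elements are isometries of $\Lambda$ acting trivially on $R$ and $\Lambda/R$, hence on $\Lambda$. They lie in $G$, and on them $\mu$ is a fixed nonzero multiple of the natural map $J\to\Lambda/R\cong R^\perp$. This proves the claim. By search we find $\tau_1,\dots,\tau_s\in G$ such that the $\mu(\tau_i)$ form a basis of $R^\perp$.

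Put $d=h\cdot f$ and $d_0=H\cdot f$. Then $1\le d\le b$. Write
\[
h=\frac d{d_0}H+ef+\lambda,\qquad \lambda\cdot H=\lambda\cdot f=0,
\]
and regard $\lambda$ as an element of $\Lambda$. If the fibres have class $nf$, each component $C$ of a fibre satisfies $0\le h\cdot C\le nd$. This bounds the projection of $\lambda$ to $R$. Replacing $h$ by $\tau_*h$, for $\tau\in G$, adds $d\mu(\tau)$ to $\lambda$. We can thus move its projection to $R^\perp$ into the parallelepiped spanned by the $d\mu(\tau_i)$. Now $-\lambda^2$ has a computable bound. The identities
\[
h^2=\frac{d^2}{d_0^2}H^2+2de+\lambda^2,\qquad
H\cdot h=\frac d{d_0}H^2+d_0e
\]
bound first $e$ and then $H\cdot h$.
\end{proof}

A family of conic bundle structures is \emph{prepared} if it is given by a smooth projective family of standard pairs $(S'_t,\alpha_t)$, together with the families of their ramification curves and residue covers, and a relatively very ample divisor $H'$.

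\begin{prop}\label{prop:conic}
Let $M$ be the structure of a pair $(S,\alpha)$ of type (A) or (B). For a prepared family $(M_t)$ of conic bundle structures, the set $\{t:M_t=M\}$ is constructible and computable.
\end{prop}

\begin{proof}
We write primes for objects on $S'=S'_t$. Their intersection numbers used below are locally constant in $t$. By Lemma \ref{lem:morphism}, $M_t=M$ exactly when there is a birational morphism $g\colon S'\to S$ with $g^*\alpha=\alpha_t$. Its graph has degree $(H'+g^*H)^2$. We first bound this degree for a suitable $g$, by bounding $H'\cdot g^*H$.

Let $E_i$ be the total transforms of the exceptional curves in a factorization of $g$. Then
\[
K_{S'}=g^*K_S+\sum E_i,\qquad P'\equiv g^*P+\sum a_iE_i,\qquad a_i\ge1 .
\]
In case (A), choose $a$ with $a(NP-K_S)-H$ effective. Since $Na_i-1\ge0$,
\[
H'\cdot g^*H\le aH'\cdot g^*(NP-K_S)\le aH'\cdot(NP'-K_{S'}).
\]
In case (B), the class $h=g_*H'$ is nef, and
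\[
c\,(h\cdot f)+\sum a_i(H'\cdot E_i)=H'\cdot D',\qquad
h^2=H'^2+\sum(H'\cdot E_i)^2 .
\]
So $h\cdot f$ and $h^2$ are bounded. By Lemma \ref{lem:halphen}, after composing $g$ with an automorphism of $(S,\alpha)$, the number $H'\cdot g^*H=H\cdot h$ is bounded as well.

It remains to express the conditions on $g$ in the form of Lemma \ref{lem:qe}. A closed subvariety of $S'\times S$ is the graph of a birational morphism exactly when it maps bijectively to $S'$ and all but finitely many points of $S$ have one preimage. Since $\Br(S)=0$, the equality $g^*\alpha=\alpha_t$ can be tested by residues along the curves of $S$. It says that the one-dimensional part of $g(\Delta')$ is $\Delta$, and that the double covers of corresponding components are isomorphic. Two nontrivial double covers of a curve are isomorphic exactly when their fibre product has two one-dimensional components. These conditions are all of the required form.
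\end{proof}

\section{The algorithm}\label{sec:alg}

Any family of structures with rationally connected total spaces can be prepared, after replacing its base by a finite disjoint union of varieties surjecting onto it. Indeed, the bases of the structures are points, rational curves or rational surfaces. The required data exist at each geometric generic point and spread out, and we conclude by Noetherian induction. We prepare the two families of Proposition \ref{prop:links} once and for all. They are the fixed data of the algorithm. For a structure $M$ put
\[
T_i(M)=\{t\in T:M_{i,t}=M\}.
\]

\begin{prop}\label{prop:neighbours}
Given a structure $M$, we can either conclude that the pliability is infinite, or compute a finite list $\cN(M)$ of structures birational to $M$ with the following property. Every link over a positive-dimensional base which starts from any model of $M$ ends in $M$ or in a member of $\cN(M)$.

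In the second case, Proposition \ref{prop:dp} or \ref{prop:conic} applies to $M$ whenever $M$ is rationally connected or is a conic bundle over a birationally ruled surface.
\end{prop}

\begin{proof}
Only links over curves matter. For a Fano threefold there are none.

For a del Pezzo fibration of degree $d\le3$, take the empty list, by Lemma \ref{lem:curve}. For $d=4$, take the conic bundle of Lemma \ref{lem:five}. For $d\ge5$ the pliability is infinite by Lemma \ref{lem:rational}.

For a conic bundle, a link over a curve gives a pencil on the base. By Enriques' criterion $P_{12}=0$ we decide whether the base is birationally ruled. If it is not, take the empty list. If it is, apply Proposition \ref{prop:types}. In case (C) the pliability is infinite by Proposition \ref{prop:C}. Otherwise list the pencils with $r\le5$ by Proposition \ref{prop:pencils}. For each pencil with $r=5$ take the del Pezzo fibration of Lemma \ref{lem:five}, and for each with $r=4$ take the partners of Lemma \ref{lem:four}. The list is complete by Lemma \ref{lem:curve}.
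\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that the base is a point or is rational, so that $X$ is rationally connected. We keep a list $\cL$ of distinct elements of $\cP(X)$, starting with the given structure, and repeat the following steps.
\begin{enumerate}
\item If $\#\cL>m$, answer no.
\item Apply Proposition \ref{prop:neighbours} to each $M\in\cL$. If it shows that the pliability is infinite, answer no.
\item If, for some $M\in\cL$, a member of $\cN(M)$ is not in $\cL$, add it and return to (1).
\item If, for some $M\in\cL$, the set $T_1(M)\setminus\bigcup_{M'\in\cL}T_2(M')$ is nonempty, choose a point $t$ of it, add $M_{2,t}$, and return to (1).
\item Answer yes and output $\cL$.
\end{enumerate}
Steps (3) and (4) are effective by Propositions \ref{prop:dp} and \ref{prop:conic}; a single structure is a family over a point. Each return to (1) enlarges $\cL$, so the procedure stops. Every structure added is birational to $X$, so a negative answer is correct. If (5) is reached, no link leads from a structure in $\cL$ to one outside it. Theorem \ref{thm:sarkisov} gives $\cL=\cP(X)$.

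If $X$ is not rationally connected, no link over a point occurs. The pliability is one for a conic bundle over a surface that is not birationally ruled, and for a del Pezzo fibration of degree at most three. It is infinite for a del Pezzo fibration of degree at least five. An irrational ruled surface has a unique pencil. So for a del Pezzo fibration of degree four, or a conic bundle with $r=5$, the set $\cP(X)$ consists of the two structures of Lemma \ref{lem:five}. In the remaining cases the procedure, without step (4), meets only conic bundles over birationally ruled surfaces, and works as before.
\end{proof}

\begin{cor}\label{cor:bir}
Let $X\to S$ and $X'\to S'$ be three-dimensional Mori fibre spaces over $\overline\QQ$, with $X$ rationally connected and of finite pliability. We can decide whether $X$ and $X'$ are birational.
\end{cor}

\begin{proof}
Run the algorithm for $m=1,2,\dots$ until it lists $\cP(X)$. If $S'$ is irrational, the answer is no. Otherwise compare the structure of $X'\to S'$ with each member of the list, using Propositions \ref{prop:dp} and \ref{prop:conic}.
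\end{proof}

\section{Families}\label{sec:family}

In this section $k$ is any algebraically closed field of characteristic zero. Apart from computability, the preceding results hold over $k$ and over its algebraically closed extensions.

\begin{lem}\label{lem:uniform}
Let $(M_u)_{u\in U}$ be a family of structures, each rationally connected or a conic bundle over a birationally ruled surface. There are finitely many varieties $U_j\to U$, jointly surjective, over each of which one of the following holds.
\begin{enumerate}
\item Every member has infinite pliability.
\item There are finitely many families whose fibres at each $u$ form a list $\cN(M_u)$. For every prepared family $(M'_t)$, the set $\{(u,t):M_u=M'_t\}$ is constructible.
\end{enumerate}
\end{lem}

\begin{proof}
By Noetherian induction we may assume that $U$ is integral, shrink it, and pass to finite covers. For Fano threefolds, the formation of any fixed reflexive power of the canonical sheaf commutes with base change after stratifying $U$. For del Pezzo fibrations, we may assume that the family is prepared; in degree four we also spread out a rational point of the generic del Pezzo surface. In degree at least five we have (1). In the other cases the proof of Proposition \ref{prop:dp} applies with $u$ as an additional parameter.

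For conic bundles, carry out the constructions of Section \ref{sec:conic} at the geometric generic point. They use finitely many objects: a standard pair with its residue covers, the morphisms and divisors certifying its type, the automorphisms $\tau_i$, the pencils with $r\le5$, and the surfaces of Lemmas \ref{lem:five} and \ref{lem:four}. Spread them out. Their required properties persist on a nonempty open set. In particular, the residue covers remain irreducible, the chosen multiple of $D$ remains globally generated, and the two surfaces chosen in Lemma \ref{lem:four} remain del Pezzo surfaces with opposite $\epsilon$. Type (C) gives (1).

In type (B), the Picard lattice and the configuration of reducible fibres are constant after shrinking, so the $\mu(\tau_i)$ remain a basis of $R^\perp$. In type (A), the list of pencils remains complete. Indeed, for rational $S$ they come from a relative Hilbert scheme of finite type, and the components of its geometric generic fibre specialize to those of its general fibre. Finally, the bounds in Proposition \ref{prop:conic} depend only on numerical data that are now constant in $u$. So its proof applies with $u$ as an additional parameter.
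\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
After stratifying the parameter space, the dimension of the base, its irregularity, and whether it is birationally ruled are constant. So are the degree of a del Pezzo fibration and the invariant $r$ of a conic bundle over an irrational ruled surface. On the strata where the last paragraph of the proof of Theorem \ref{thm:main} gives the pliability directly, there is nothing to prove. On the others, Lemma \ref{lem:uniform} applies to all structures met by the procedure.

We prove the following assertion by descending induction on $j\ge1$. Suppose that we have $j$ such families over $U$, whose fibres at each $u$ form a set $\cL_u$ of $j$ distinct, mutually birational structures. Then the locus of pliability at most $m$ is constructible. For $j>m$ it is empty.

Let $j\le m$. Images of constructible sets are constructible, so we may apply Lemma \ref{lem:uniform} to the $j$ families and assume that its second alternative holds for each. The set $U_0$ on which neither step (3) nor step (4) adds a structure to $\cL_u$ is then constructible. On $U_0$ the pliability is $j$.

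The complement of $U_0$ is covered by the images of finitely many locally closed subvarieties of $U$, for step (3), and of $U\times T$, for step (4). Over each of them we have a $(j+1)$-st family, birational to the others and distinct from them at every point. By induction, the locus of pliability at most $m$ in each of these varieties is constructible. The desired locus is the union of $U_0$ and their images. The case $j=1$ is the theorem.
\end{proof}

\end{document}
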